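\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{classthm}{Classification Theorem}
\newtheorem*{trithm}{Triunduloid Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\arccoth}{arccoth}

\begin{document}

\title[Coplanar $k$-unduloids in hyperbolic space]
{Coplanar $k$-Unduloids in Hyperbolic Space are Classified by Spherical Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

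\begin{abstract}
We classify the Alexandrov-embedded surfaces of constant mean curvature $H>1$ in hyperbolic space that have genus zero and $k\ge3$ coplanar ends. For every~$H$, they correspond bijectively to the spherical metrics on the disk with $k$ completion points. Surfaces with three ends are always coplanar, and they correspond to triples of distinct points on the sphere. This determines which neck radii occur, and how often. The proof uses a Lawson cousin to convert the free boundary problem for half of the surface into a Dirichlet problem for a spacelike graph.
\end{abstract}

\maketitle

\section{Introduction}

For each $H>1$, hyperbolic space $\Hy^3$ contains a family of embedded periodic surfaces of revolution with constant mean curvature (CMC)~$H$. These \emph{unduloids} run from a chain of spheres to a cylinder. Korevaar, Kusner, Meeks and Solomon~\cite{KKMS} showed that every end of a properly embedded surface of finite topology with this mean curvature converges to an unduloid. They also showed that the unduloids are the only examples with two ends, and that every example with three ends has a mirror plane. This leaves the next case open: which surfaces of genus zero have three ends?

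In $\R^3$ the corresponding question was answered by Gro{\ss}e-Brauckmann, Kusner and Sullivan~\cite{GKS1}, who then treated any number of coplanar ends~\cite{GKS2}. In $\Hy^3$ there are constructions by loop group methods. Schmitt, Kilian, Kobayashi and Rossman~\cite{SKKR} obtained immersed trinoids, and Raujouan~\cite{Rau} obtained Alexandrov-embedded surfaces with small necks and any number of ends. Trinoids with $H=1$ are well understood through their holomorphic representation (see~\cite{Dan}). For $H>1$ we know of no earlier classification with more than two ends.

We call an Alexandrov-embedded CMC surface of genus zero with $k$ ends a \emph{$k$-unduloid}. It is \emph{coplanar} if the ideal points of its ends lie on a circle, which is automatic for $k=3$. Let $\M_k(H)$ be the set of congruence classes of coplanar $k$-unduloids with mean curvature~$H$ and cyclically labeled ends. Let $\D_k$ be the space of spherical metrics on the open disk whose completion adds exactly $k$ points. It is a connected manifold of dimension $2k-3$~\cite{GKS2}. Precise definitions are in Section~\ref{sec:back}. Throughout, we write
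\[
\kappa:=H+\sqrt{H^2-1},\qquad d(R):=\pi\,(1+\kappa\sinh R-\cosh R).
\]
The neck radius $R$ of an unduloid ranges over $(0,\arccoth\kappa]$, and $d$ maps this interval bijectively onto $(0,\pi]$.

\begin{classthm}
For every $H>1$ and $k\ge3$ there is a bijection $\Phi\colon\M_k(H)\to\D_k$. If the $i$th end of $M$ has neck radius $R_i$, then the two adjacent completion points of $\Phi(M)$ develop to points of $\Sp^2$ at distance $d(R_i)$.
\end{classthm}

For three ends the answer is explicit.

\begin{trithm}
Let $H>1$. Up to congruence, the $3$-unduloids in $\Hy^3$ with mean curvature $H$ and labeled ends correspond bijectively to the ordered triples of distinct points of $\Sp^2$, modulo rotation. Neck radii $R_1,R_2,R_3$ occur if and only if the numbers $d_i=d(R_i)$ satisfy
\[
d_1\le d_2+d_3,\quad d_2\le d_3+d_1,\quad d_3\le d_1+d_2,\quad d_1+d_2+d_3\le2\pi .
\]
There are exactly two such surfaces if all four inequalities are strict, and exactly one otherwise.
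\end{trithm}

Our starting point is the proof by Gro{\ss}e-Brauckmann, Korevaar, Kusner, Ratzkin and Sullivan~\cite{GKKRS} that coplanar $k$-unduloids in $\R^3$ are nondegenerate, which builds on~\cite{KKR}. A variation of the upper half $M^+$ that respects the mirror satisfies a Neumann condition, and so escapes the maximum principle. Their idea is to pass to the cousin surface. If the spherical metric does not change, the conjugate variation satisfies a Dirichlet condition, and the maximum principle applies. We carry out this exchange of boundary conditions for the nonlinear problem in $\Hy^3$, where it gives both uniqueness and existence.

There are two obstacles. The first is to define $\Phi$. In $\R^3$ it comes from a Hopf projection, which collapses each boundary curve of the cousin in $\Sp^3$ to a point. For a surface in $\Hy^3$ the boundary curves of that cousin are still great circles, but they need not be fibers of one Hopf fibration. We use instead the gradient of the distance $s$ to the mirror, and carry it to Lawson's cousin in~$\R^3$. This gives a map $\Pi\colon M^+\to\Sp^2$ which is an immersion in the interior and is constant on each boundary curve. We show that $s$, as a function on the resulting spherical surface, has a spacelike graph of prescribed mean curvature in the spacetime
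\[
-ds^2+\frac{g_{\Sp^2}}{\kappa^2-\tanh^2 s}.
\]
The free boundary condition becomes the condition that $s$ vanish at the $k$ completion points. The correspondence is reversible (Proposition~\ref{prop:dual}), so there is no period problem. It is in the spirit of Calabi's duality between minimal and maximal graphs and its extension by Lee~\cite{Lee}.

The second obstacle is that the equation for this graph is not monotone in~$s$, so two solutions cannot be compared by vertical translation. We compare them along a longest timelike curve, as Brill and Flaherty~\cite{BF} did for maximal hypersurfaces. This needs a curvature inequality (Lemma~\ref{lem:energy}), which holds for every $H>1$. The same inequality makes the linearized Dirichlet problem invertible. That is our counterpart of the injectivity theorem of~\cite{GKKRS}, and it drives the existence proof.

We do not treat higher genus, and we do not decide which of the surfaces are embedded.

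\section{Background}\label{sec:back}

\subsection{Unduloids and $k$-unduloids}
We regard $\Hy^3$ as a sheet of the hyperboloid $\ip XX=-1$ in $\R^{3,1}$. For a CMC immersion~$X$, let $N$ be the unit normal opposite to the mean curvature vector. The shape operator $S$ is given by $\nabla_vN=Sv$, so that $\operatorname{tr}S=2H=\kappa+1/\kappa$. We orient the surface by $Jv=N\times v$ and write $*\alpha:=\alpha\circ J$ for a one-form~$\alpha$.

\begin{definition}
A \emph{$k$-unduloid} is a proper CMC immersion of a sphere with $k$ punctures, such that each end is embedded and the immersion extends to a proper immersion of a three-manifold bounded by the surface. The mean curvature vector must point into this three-manifold.
\end{definition}

This includes every properly embedded CMC surface with the same topology. We use two facts from~\cite{KKMS}. For each $R\in(0,\arccoth\kappa]$ there is exactly one unduloid with neck radius~$R$, up to congruence. Every properly embedded annular end with $H>1$ converges smoothly to an unduloid. In particular, each end has a neck radius and a single ideal point.

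\subsection{Coplanar surfaces}
Let $P$ be the plane $\ip Xe=0$, where $e$ is a unit spacelike vector, and let $s$ be the signed distance to~$P$. Along a CMC immersion we put
\[
T:=\tanh s,\qquad \nu:=\ip N{\partial_s},\qquad
f:=\ip Xe=\sinh s,\qquad n:=\ip Ne=\nu\cosh s .
\]
Since $\Delta X=2X-2HN$ and $\Delta N=2HX-|S|^2N$, we have
\begin{equation}\label{eq:super}
\Delta(n-Hf)=-(|S|^2-2H^2)\,n .
\end{equation}
So $n-Hf$ is superharmonic wherever $n\ge0$. This function is familiar from height estimates for CMC graphs.

\begin{lemma}\label{lem:alex}
Let $M$ be a $k$-unduloid, $k\ge2$, whose ideal points lie on $\partial_\infty P$. Then $M$ is symmetric in~$P$. Its upper half $M^+=\{s\ge0\}$ is a closed disk with $k$ boundary points removed, and it meets $P$ orthogonally. On $M^+$ we have
\begin{equation}\label{eq:grad}
\nu\ge HT .
\end{equation}
\end{lemma}

\begin{proof}
Fix a geodesic perpendicular to~$P$, and consider the planes orthogonal to it. Each of them other than $P$ cuts off a compact part of~$M$. So Alexandrov reflection runs as for a compact surface; see~\cite{LR,KKMS}, and \cite{GKS1} for its use on Alexandrov-embedded surfaces. It cannot stop before reaching~$P$, since $M$ is not compact. Applying it from both sides shows that $M$ is symmetric in~$P$. It also shows that the translation field of the geodesic has nonnegative normal component on~$M^+$. Along the geodesic this field is~$\partial_s$. The geodesic was arbitrary, so $\nu\ge0$.

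Each end is a tube around a geodesic asymptotic to~$P$, so it crosses~$P$. Hence all punctures lie on the fixed circle of the reflection, and $M^+$ is as stated. The ends are conformally punctured disks. The function $n-Hf$ is bounded and superharmonic on~$M^+$, and it vanishes on the boundary. So it is nonnegative, which is~\eqref{eq:grad}.
\end{proof}

For $k\ge3$ the plane $P$ is unique. Otherwise $M$ would be symmetric in every plane through some geodesic, and so would be a surface of revolution. We label the ends in the cyclic order given by the orientation of $\partial M^+$, and write $\gamma_i$ for the boundary curve from the $i$th end to the next. The set $\M_k(H)$ consists of these labeled surfaces, modulo orientation-preserving isometries.

\subsection{Spherical metrics with $k$ completion points}
A \emph{$k$-point metric} is a metric of curvature one on an oriented open disk~$D$, whose completion is obtained by adding exactly $k$ points $p_1,\dots,p_k$, labeled in cyclic order. It has a developing map $D\to\Sp^2$, unique up to rotation, which extends to the completion. We let $\D_k$ be the space of these metrics modulo isometries preserving orientation and labels.

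For $0<d\le\pi$, let $D(d)$ be the universal cover of the complement of two points of $\Sp^2$ at distance~$d$. It is a $2$-point metric. A shortest arc between its two completion points cuts it into two \emph{halves}. We need the following facts from~\cite{GKS2}. The description of the ends goes back to Nevanlinna~\cite{Nev}.

\begin{proposition}\label{prop:kpoint}
Let $D$ be a $k$-point metric with $k\ge2$, and let $d_i$ be the distance between the developed images of $p_{i-1}$ and~$p_i$.
\begin{enumerate}
\item[(a)] Each $p_i$ has a punctured neighborhood isometric to the universal cover of a punctured spherical disk.
\item[(b)] Each $d_i$ is positive. The completion of $D$ is a compact polygon with $k$ ends attached, the $i$th of which is isometric to a half of $D(d_i)$. If $k=2$, then $D=D(d_1)$.
\item[(c)] Developing the completion points identifies $\D_3$ with the space of ordered triples of distinct points of $\Sp^2$, modulo rotation.
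\end{enumerate}
\end{proposition}

\subsection{The Lawson cousin}
Let $X$ be a simply connected surface in $\Hy^3$ with constant mean curvature~$H$. Then $\det(S-\kappa)=\det S-1$. So the metric of $X$ and the operator $S-\kappa$ satisfy the Gauss and Codazzi equations in~$\R^3$. They define an immersion $\xi$ into $\R^3$ with mean curvature $H-\kappa$, which is a cousin of $X$ in the sense of Lawson~\cite{Law}. Conversely, $\xi$ determines $X$ up to congruence.

Let $F\colon T_X\Hy^3\to\R^3$ be the oriented isometry that takes $dX$ to $d\xi$, and hence $N$ to the normal of~$\xi$. The two shape operators differ by~$\kappa$. Therefore every vector field $w$ along $X$ satisfies
\begin{equation}\label{eq:frame}
d(Fw)=F\nabla w-\kappa\,{*d\xi}\times Fw .
\end{equation}

\section{Cousins and the classifying map}\label{sec:cousin}

\subsection{The projection to the sphere}
We define
\[
\Pi:=F\partial_s\in\Sp^2,\qquad V:=\cosh s\;\Pi=F(e+fX).
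\]
The Euclidean analogue of $\Pi$ is the Hopf projection used in~\cite{GKS1,GKKRS}. Since $\nabla(e+fX)=f\,dX$, equation~\eqref{eq:frame} gives
\begin{equation}\label{eq:linear}
df=\ip V{d\xi},\qquad dV=f\,d\xi-\kappa\,{*d\xi}\times V .
\end{equation}
Equivalently, with ${}^\top$ denoting the part orthogonal to~$\Pi$,
\begin{equation}\label{eq:dPi}
ds=\ip\Pi{d\xi},\qquad d\Pi=T\,d\xi^\top+\kappa\,\Pi\times{*d\xi}.
\end{equation}
Choose a positive orthonormal frame $(e_1,m,\partial_s)$ of $\Hy^3$ with $e_1$ tangent to the surface. Then $e_2:=Je_1=\nu m+\mu\,\partial_s$, where $\mu^2=1-\nu^2$, and~\eqref{eq:dPi} reads
\begin{equation}\label{eq:diag}
d\Pi(e_1)=-(\kappa\nu-T)\,Fe_1,\qquad d\Pi(e_2)=-(\kappa-\nu T)\,Fm .
\end{equation}
Since $\kappa>1$, the map $\Pi$ is an orientation-preserving immersion exactly where $\kappa\nu>T$.

We can also solve \eqref{eq:dPi} for~$d\xi$, because the operator $\Pi\times{*}$ is an involution on one-forms with values orthogonal to~$\Pi$. With
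\[
a(s):=(\kappa^2-T^2)^{-1/2},
\]
equation~\eqref{eq:dPi} is equivalent to $d\xi=\theta$, where
\begin{equation}\label{eq:theta}
\theta:=\Pi\,ds+a^2\bigl(\kappa\,\Pi\times{*d\Pi}-T\,d\Pi\bigr).
\end{equation}

\subsection{The dual graph}
Let $(D,g_D)$ be an oriented surface of curvature one. We give $\R\times D$ the Lorentzian metric
\[
-ds^2+a(s)^2g_D=a^2(-dt^2+g_D),\qquad t:=\int_0^s\frac{ds}{a}.
\]
We describe a graph by either of the functions $s$ and~$t$. Primes denote derivatives in~$s$. Define $h(s)$ by
\[
\kappa\,a^2h=1+(a^2T)' .
\]
A graph is spacelike if $|\nabla t|<1$, and we then put $W:=\sqrt{1-|\nabla t|^2}$. The divergence of its future unit normal, which we call its \emph{expansion}, is $a^{-1}\bigl(\dv(\nabla t/W)+2a'/W\bigr)$. The \emph{dual equation} asks that the expansion be $-h$:
\begin{equation}\label{eq:dual}
\dv\frac{\nabla t}{W}+\frac{2a'}{W}+ah=0 .
\end{equation}
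Solutions are always understood to be smooth and spacelike.

It will help to have explicit formulas. With $E:=1-T^2$ and $\eps:=\kappa^2-1$, we have $a^{-2}=E+\eps$ and $a'/a=a^2TE$, and
\begin{equation}\label{eq:h}
\kappa h=a^2\bigl(\eps^2+(3\eps+2)E\bigr)=3\eps+2-2\kappa^2\eps\,a^2 .
\end{equation}
The first expression gives
\begin{equation}\label{eq:hbig}
h>2\kappa\,a^2E\ge 2|a'|/a .
\end{equation}
In particular, a solution has $\Delta t<0$ at each critical point. So it has no interior minimum, and it is not constant on any open set.

\begin{proposition}\label{prop:dual}
Let $D$ be a simply connected oriented surface.
\begin{enumerate}
\item[(a)] Suppose $X\colon D\to\Hy^3$ has constant mean curvature $H$ and satisfies $\kappa\nu>T$. Then $s$ solves~\eqref{eq:dual} for the metric $g_D=\Pi^*g_{\Sp^2}$. Its graph is conformal to~$X$, and
\begin{equation}\label{eq:W}
W=\frac{\kappa\nu-T}{\kappa-\nu T}.
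\end{equation}
\item[(b)] Every solution of~\eqref{eq:dual}, for any spherical metric on~$D$, arises in this way. The immersion $X$ is unique up to orientation-preserving isometries that preserve~$s$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B'=a^2h$. Then \eqref{eq:dual} is the Euler--Lagrange equation of $\int(a^2W+B)\,dA$, whose first term is the area of the graph. Suppose $Y=(s,\Pi)$ is a conformal spacelike immersion with $\Pi$ orientation-preserving, and let $z=x+iy$ be a conformal coordinate. Then $Y$ parametrizes a solution if and only if it is critical for
\[
\int\tfrac12\bigl(a^2|\nabla\Pi|^2-|\nabla s|^2\bigr)+B(s)\ip\Pi{\Pi_x\times\Pi_y}\;dx\,dy .
\]
The Euler--Lagrange equations of this integral are
\begin{align}
\Delta s&=-aa'|\nabla\Pi|^2-a^2h\,\ip\Pi{\Pi_x\times\Pi_y},\label{eq:ELs}\\
\dv(a^2\nabla\Pi)^\top&=a^2h\;\Pi\times(s_x\Pi_y-s_y\Pi_x).\label{eq:ELPi}
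\end{align}
Since $Y$ is conformal, the Euler--Lagrange vector is normal to~$Y$. So \eqref{eq:ELPi} implies \eqref{eq:ELs} wherever $ds\ne0$.

For any map $Y$ on a Riemann surface, the form~\eqref{eq:theta} satisfies
\[
\ip{\theta(\partial_z)}{\theta(\partial_z)}=s_z^2-a^2\ip{\Pi_z}{\Pi_z},\qquad
d\theta=\kappa\,\Pi\times d(a^2{*d\Pi})-\kappa a^2h\;ds\wedge d\Pi .
\]
Thus $\theta$ is conformal exactly when $Y$ is, and $\theta$ is closed exactly when \eqref{eq:ELPi} holds.

(a) By~\eqref{eq:diag}, the metric induced by $Y$ is $a^2(\kappa\nu-T)^2$ times the metric of~$X$. Comparing area elements gives~\eqref{eq:W}. The form $\theta=d\xi$ is closed, so \eqref{eq:ELPi} holds. The set where $ds\ne0$ is dense, because a surface equidistant from $P$ has $|H|<1$. Hence \eqref{eq:ELs} holds too.

(b) Let $\Pi$ be a developing map, and give $D$ the conformal structure of the graph. Then $\theta$ is closed and conformal, so $\theta=d\xi$ for a conformal map $\xi\colon D\to\R^3$ satisfying \eqref{eq:dPi} and~\eqref{eq:linear}. It is an immersion because $d\Pi\ne0$. Let $N_0$ be its normal and $H_0$ its mean curvature, so that $d{*d\xi}=2H_0N_0\,dA$. Differentiating the second equation of~\eqref{eq:linear} gives
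\[
0=d(dV)=(1-2\kappa H_0-\kappa^2)\,N_0\times V\;dA .
\]
Here $N_0\times V\ne0$ wherever $ds\ne0$, which is a dense set. So $H_0=H-\kappa$, and $\xi$ is the cousin of an immersion $X$ with mean curvature~$H$.

By \eqref{eq:frame} and~\eqref{eq:linear}, the vector $F^{-1}V-fX\in\R^{3,1}$ is constant. It is a spacelike unit vector, so after an isometry it equals~$e$. Then $s$ is the distance from $X$ to~$P$, and $\Pi=F\partial_s$. Since $\Pi$ preserves orientation, $\kappa\nu>T$. Finally, the solution determines $\theta$ up to rotation, and so it determines~$X$.
\end{proof}

\subsection{The classifying map}
On an open spherical surface, let $\rho$ denote the distance to the completion boundary. Given a solution of~\eqref{eq:dual}, we define $\nu$ by~\eqref{eq:W}.

\begin{definition}
A solution of~\eqref{eq:dual} is \emph{admissible} if $0<t\le\rho$ and $\nu\ge HT$.
\end{definition}

As $|\nabla t|<1$, the bound $t\le\rho$ simply expresses the Dirichlet condition $s=0$ on the completion boundary.

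\begin{proposition}\label{prop:Phi}
Let $M$ be as in Lemma~\ref{lem:alex}. Then $\Pi$ induces a $k$-point metric $\Phi(M)$ on the interior of~$M^+$, with one completion point for each curve~$\gamma_i$. The function $s$ is an admissible solution on $\Phi(M)$.
\end{proposition}

\begin{proof}
By \eqref{eq:grad} we have $\kappa\nu-T\ge(\kappa H-1)T$, which is positive in the interior. So Proposition~\ref{prop:dual} applies. By~\eqref{eq:diag}, the spherical metric $g_D$ and the induced metric $g$ satisfy $cs^2g\le g_D\le Cg$. On $\gamma_i$ we have $\nu=T=0$, so $\gamma_i$ has $g_D$-length zero. It therefore defines a single completion point~$p_i$.

The ends of $M^+$ converge to halves of unduloids, which meet $P$ orthogonally. So for small $c>0$ the set $\{s<c\}$ consists of $k$ disjoint collars of the~$\gamma_i$, whose widths tend to zero with~$c$. The function $t$ is $1$-Lipschitz for~$g_D$. A path between different collars must reach $\{s=c\}$, so the points $p_i$ are distinct.

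Along any $g_D$-Cauchy sequence, $s$ converges. If the limit is positive, the sequence is also $g$-Cauchy, and it converges in the interior. If the limit is zero, it converges to some~$p_i$. So there are no other completion points, and $t\le\rho$.
\end{proof}

\begin{example}
Let $U$ be the unduloid with neck radius~$R$ and axis in~$P$. Its neck semicircle lies in a mirror plane perpendicular to~$P$, whose normal is~$e_1$. By~\eqref{eq:frame}, $Fe_1$ is constant along the semicircle. So $\Pi$ moves monotonically along a great circle, with speed $\kappa-\nu T$. In terms of the polar angle~$\psi$ we have $\sinh s=\sinh R\sin\psi$ and $\nu=\cosh R\sin\psi/\cosh s$. The length of the image is therefore
\[
\int_0^\pi\Bigl(\kappa\sinh R-\frac{\cosh R\,\sinh^2R\,\sin^2\psi}{1+\sinh^2R\,\sin^2\psi}\Bigr)d\psi=d(R)\le\pi .
\]
Hence $\Phi(U)=D(d(R))$. Every $2$-point metric thus comes from an unduloid.
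\end{example}

\section{The Dirichlet problem for the dual graph}\label{sec:dirichlet}

We now show that each $k$-point metric carries exactly one admissible solution.

\subsection{A curvature inequality}

\begin{lemma}\label{lem:energy}
Let $v$ be a future unit timelike vector at a point of $\R\times D$ with $s\ge0$. Then
\[
\tfrac12h^2+\Ric(v,v)-dh(v)>0 .
\]
\end{lemma}

\begin{proof}
Write $v^0=ds(v)\ge1$. The warped product formulas give
\[
\Ric(v,v)=-2\,\frac{a''}{a}+\bigl((v^0)^2-1\bigr)\Bigl(\frac1{a^2}-\Bigl(\frac{a'}a\Bigr)'\Bigr).
\]
Differentiating $a'/a=a^2TE$, we find
\[
\Bigl(\frac{a'}a\Bigr)'=a^4\bigl(E^3+\eps E(3E-2)\bigr),\qquad
\frac{a''}a=a^4\bigl(E^2+\eps E(3E-2)\bigr).
\]
The first quantity is at most $a^4(E+\eps)^3=a^{-2}$. Hence $\Ric(v,v)\ge-2a''/a$. Since $3E-2\le E$, the second is at most $\kappa^2a^4E^2$, which is less than $h^2/4$ by~\eqref{eq:hbig}. Finally, $a$ increases for $s\ge0$, so $h'\le0$ by~\eqref{eq:h}.
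\end{proof}

\subsection{Interior estimates}

\begin{lemma}\label{lem:interior}
An admissible solution satisfies $T\le1/H$ and $W\ge cT$, with $c=c(H)>0$. On the set $\{\rho\ge\delta\}$, the functions $t$ and $W$ have positive lower bounds, and each derivative of $t$ is bounded. These bounds depend only on $H$ and~$\delta$.
\end{lemma}

\begin{proof}
The first two claims follow from $1\ge\nu\ge HT$ and~\eqref{eq:W}. We may assume $\delta<1$. Given a point with $\rho\ge\delta$, pull the solution back by the exponential map to a spherical disk of radius~$\delta$. Let $r$ be the distance to the center, and put $\psi=\eta(\delta^2-r^2)$.

Suppose $t-\psi$ is negative somewhere. Then it has an interior minimum. There the gradients of $t$ and $\psi$ agree and their Hessians are ordered, so $\dv(\nabla t/W)\ge-C\eta$. But \eqref{eq:dual} gives $\dv(\nabla t/W)\le-ah\le-c$. For small $\eta=\eta(H)$ this is a contradiction. So $t\ge\eta\delta^2$ at the center.

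Thus $W$ is bounded below, and \eqref{eq:dual} is uniformly elliptic. The remaining bounds are the standard interior estimates~\cite[Chapters 6 and 13]{GT}.
\end{proof}

\subsection{Uniqueness}

\begin{theorem}\label{thm:unique}
A $k$-point metric $D$, with $k\ge2$, carries at most one admissible solution.
\end{theorem}

\begin{proof}
Suppose $t_1$ and $t_2$ are admissible, and $t_2>t_1$ somewhere. Let $\ell$ be the supremum of the lengths of future timelike curves from the first graph to the second. It is positive and finite.

We first show that long curves stay away from the completion boundary. Let $(t(\sigma),x(\sigma))$, $0\le\sigma\le1$, be such a curve, and write $\rho(\sigma)=\rho(x(\sigma))$. Since $t-t_2(x)$ increases along it, we have $0\le t(\sigma)\le t_2(x(\sigma))\le\rho(\sigma)$. So the part before $\sigma$ has length at most $C\rho(\sigma)$. For the part after~$\sigma$,
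\[
\int_\sigma^1\bigl(\dot t-|\dot x|\bigr)\le t(1)-t(\sigma)-\rho(1)+\rho(\sigma)\le\rho(\sigma).
\]
By the Cauchy--Schwarz inequality, that part has length at most $C\sqrt{\rho(\sigma)}$. Hence there is a $\delta>0$ such that every curve of length at least $\ell/2$ projects into $\{\rho\ge\delta\}$.

Take curves whose lengths tend to~$\ell$, and develop them into $\R\times\Sp^2$. Develop also the first graph near their initial points, and the second graph near their final points. The curves are uniformly Lipschitz when parametrized by~$t$. By Lemma~\ref{lem:interior}, a subsequence converges to a causal curve $\gamma$ joining two local solutions of~\eqref{eq:dual}. Length is upper semicontinuous, so $\gamma$ has length at least~$\ell$.

Any timelike curve close to $\gamma$ that joins the two local solutions lifts back to $\R\times D$, alongside the approximating curves, after an arbitrarily small change at its ends. So its length is at most~$\ell$. Thus $\gamma$ locally maximizes length between the two solutions. It is therefore a timelike geodesic of length $\ell$ orthogonal to both.

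Parametrize $\gamma$ by arclength, and let $E_1,E_2$ be a parallel orthonormal frame normal to it. Vary $\gamma$ in the directions $\varphi E_1$ and $\varphi E_2$, keeping its ends on the two graphs. Both graphs have expansion~$-h$. So the sum of the two second variations of length is
\[
\bigl[-h\varphi^2\bigr]_0^\ell-\int_0^\ell\bigl(2\dot\varphi^2-\Ric(\dot\gamma,\dot\gamma)\varphi^2\bigr).
\]
Choose $\varphi>0$ with $\dot\varphi=-\frac12h\varphi$. The sum becomes
\[
\int_0^\ell\varphi^2\bigl(\tfrac12h^2+\Ric(\dot\gamma,\dot\gamma)-dh(\dot\gamma)\bigr),
\]
which is positive by Lemma~\ref{lem:energy}. This contradicts maximality. So $t_2\le t_1$, and by symmetry $t_1=t_2$.
\end{proof}

\subsection{Existence}

\begin{theorem}\label{thm:exist}
Every $k$-point metric $D$ carries an admissible solution.
\end{theorem}

\begin{proof}
Identify $D$ diffeomorphically with the unit disk, and let $\Omega_\sigma$ be the concentric disk of radius $\sigma<1$. Let $I$ be the set of $\sigma\in(0,1)$ for which \eqref{eq:dual} has a solution that is smooth and spacelike on $\overline\Omega_\sigma$ and vanishes on the boundary.

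Any such solution is admissible on~$\Omega_\sigma$. Indeed, it has no interior minimum, so it is positive. The corresponding CMC surface has $\kappa\nu>T\ge0$, so $n-Hf$ is superharmonic by~\eqref{eq:super}. On the boundary, $n-Hf=\nu=W$. Therefore
\begin{equation}\label{eq:minW}
n-Hf\ge\min_{\partial\Omega_\sigma}W>0 .
\end{equation}

\emph{The set $I$ contains all small $\sigma$.} After rescaling the domain and $t$ by $1/\sigma$, the equation is a small perturbation of the flat maximal surface equation on a fixed domain. The implicit function theorem applies at $t=0$.

\emph{The set $I$ is open.} Let $v$ be the future unit normal of a solution, and let $A$ be its second fundamental form. Under the normal variation $uv$, the sum of the expansion and $h$ changes at the rate
\[
\Delta u-\bigl(|A|^2+\Ric(v,v)-dh(v)\bigr)u .
\]
Since $|A|^2\ge\frac12h^2$, Lemma~\ref{lem:energy} shows that this operator is invertible with Dirichlet conditions. The implicit function theorem applies again.

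\emph{The set $I$ is closed.} Let $\sigma$ range over a compact subinterval of $(0,1)$. We need a uniform lower bound for~$W$ on the boundary, and we use a barrier as in~\cite{BS}. Let $\rho$ be the distance to $\partial\Omega_\sigma$. Choose $\delta>0$ so that $\rho$ is smooth, with $|\Delta\rho|\le C$, on the collar $\{\rho\le\delta\}$. By Lemma~\ref{lem:interior} we have $|\nabla t|^2\le1-ct^2$. So $t\le(1-\eta)\delta$ on $\{\rho=\delta\}$, for a uniform $\eta>0$.

Define $\psi(\rho)$ by $\psi(0)=0$ and
\[
\frac{\psi_\rho}{\sqrt{1-\psi_\rho^2}}=Q(\rho):=Q_0e^{-L\rho}.
\]
If $t-\psi$ has an interior maximum in the collar, then at that point \eqref{eq:dual} gives
\[
0\le(C-L)Q+C(1+Q),
\]
with $C$ independent of $L$ and~$Q_0$. Fix $L>3C$. Then take $Q_0$ so large that $Q\ge1$ on the collar and $\psi(\delta)\ge(1-\eta)\delta$. There can now be no interior maximum, so $t\le\psi$ on the collar. This bounds $W$ below on the boundary.

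By \eqref{eq:minW} and~\eqref{eq:W}, $W$ is then bounded below on all of $\Omega_\sigma$. Global H\"older and Schauder estimates~\cite{GT} show that $I$ is closed.

Hence $I=(0,1)$. As $\sigma\to1$, Lemma~\ref{lem:interior} gives a subsequence converging smoothly on compact subsets of $D$ to a positive solution. The inequalities $t\le\rho$ and $\nu\ge HT$ pass to the limit.
\end{proof}

\section{From spherical metrics to surfaces}\label{sec:recover}

Fix $D\in\D_k$ and its admissible solution. Let $X\colon D\to\Hy^3$ be the CMC immersion given by Proposition~\ref{prop:dual}. We must show that $X$ is the upper half of a $k$-unduloid.

\subsection{The boundary curves}

\begin{proposition}\label{prop:boundary}
One can attach a boundary line $\gamma_i$ to $D$ at each completion point, so that $X$ extends smoothly and meets $P$ orthogonally along~$\gamma_i$. Reflection in $P$ then gives a complete CMC surface $M$ with bounded second fundamental form.
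\end{proposition}

\begin{proof}
Let $r$ be the distance to~$p_i$. Choose $r_0$ so small that $\{r<2r_0\}$ is as in Proposition~\ref{prop:kpoint}(a) and $\rho=r$ there. Put $\Omega=\{r<r_0\}$ and $\Gamma=\{r=r_0\}$, and give $\Omega$ the conformal structure of~$X$. By Lemma~\ref{lem:interior}, on each set $\{\delta\le r\le r_0\}$ the metric of $X$ is uniformly equivalent to~$g_D$, with bounded derivatives.

The bordered surface $\Omega\cup\Gamma$ is simply connected, and its border is a line. So it is conformally either a closed half-plane or the strip $\{0<x\le1\}$. Let $u$ be the harmonic measure of~$\Gamma$. It equals $1$ in the first case and $x$ in the second. By~\eqref{eq:ELs}, $s$ is a positive superharmonic function, and it is bounded below on~$\Gamma$. Hence $u\le Cs$. Since $s\to0$ at~$p_i$, we are in the second case, and
\begin{equation}\label{eq:hopf}
s\ge cx .
\end{equation}
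On the other hand, $u$ is close to $1$ in a uniform neighborhood of~$\Gamma$. The Harnack inequality then gives $u\ge c(\delta)>0$ on $\{r\ge\delta\}$. So $r\to0$ uniformly as $x\to0$.

It follows that $Y=(s,\Pi)$ extends continuously to the line $\gamma_i=\{x=0\}$, where it is constant. Regard $Y$ as a map to $\R^4$, and subtract that constant. By \eqref{eq:ELs} and~\eqref{eq:ELPi} we have $|\Delta Y|\le C|\nabla Y|^2$. We now follow Heinz's method for boundary regularity. On a strip $\{0<x<x_0\}$ where $C|Y|\le\frac12$, each function $\pm Y^\alpha+C|Y|^2$ is bounded and subharmonic, and it vanishes on~$\gamma_i$. So $|Y|\le C_1x$.

Heinz's interior estimate~\cite{Hei} states that, under these two inequalities for $\Delta Y$ and~$Y$, the gradient at the center of a disk is at most a constant times $\sup|Y|$ divided by the radius. Thus $\nabla Y$ is bounded near~$\gamma_i$, and so is $\Delta Y$. Linear elliptic theory now shows that $Y$ is smooth up to~$\gamma_i$, with bounds that are uniform along~$\gamma_i$.

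Consequently $\theta$ extends smoothly. By~\eqref{eq:hopf} we have $s_x\ge c$ on~$\gamma_i$, so $|\theta|$ is bounded below near~$\gamma_i$. Therefore $\xi$ and $X$ extend as conformal immersions, with bounded curvature and with metric comparable to $dx^2+dy^2$. On $\gamma_i$ we have $s=0$ and $d\Pi(e_1)=0$, so $\nu=0$ by~\eqref{eq:diag}. Thus $X$ meets $P$ orthogonally, and it extends by reflection.

Away from these $k$ strips, $\rho$ is bounded below, by~\eqref{eq:hopf} and $t\le\rho$. There Lemma~\ref{lem:interior} bounds the curvature and shows that the metric is comparable to~$g_D$. So $M$ is complete, with bounded second fundamental form.
\end{proof}

\subsection{The ends}

\begin{proposition}\label{prop:ends}
The surface $M$ is a coplanar $k$-unduloid. The neck radius $R_i$ of its $i$th end satisfies $d(R_i)=d_i$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:kpoint}(b), the $i$th end of $D$ is a half of $D(d_i)$. Let $\tau$ be the deck transformation of $D(d_i)$ that shifts one sheet into this half. Let $U$ be the unduloid with $\Phi(U)=D(d_i)$, as in the Example.

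By Lemma~\ref{lem:interior}, every subsequence of $s\circ\tau^j$ has a further subsequence converging to an admissible solution on $D(d_i)$. By Theorem~\ref{thm:unique}, the limit is the solution belonging to~$U$. So the whole sequence converges to it.

Let $q\in D(d_i)$ be the top of a neck of~$U$. Since $M$ has bounded curvature, the pointed surfaces $(M,\tau^jq)$ subconverge after isometries preserving~$P$. Any limit shares an open set with~$U$, so by unique continuation it covers~$U$. The covering has one sheet, because the limit is the double of its upper half and $U^+$ is simply connected. Thus, for every $L$ and all large~$j$, the surface $M$ near $\tau^jq$ is a small normal graph over $L$ periods of a copy of~$U$ with axis in~$P$.

These graphs overlap to form an annular end of~$M$. The centers of its necks are the vertices of a broken geodesic in~$P$. Its edge lengths tend to the period of~$U$, and its turning angles tend to zero. In a hyperbolic plane, the tail of such a path is a quasigeodesic ray. So points far apart along the end are far apart in~$\Hy^3$, while other pairs of points lie on a common embedded graph. Hence the end is properly embedded, and its ideal point lies on $\partial_\infty P$. Its neck radius is that of~$U$.

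The upper halves of these $k$ ends are disjoint half-strips in $M^+=D\cup\bigcup\gamma_i$. Together they contain both ends of every~$\gamma_i$. What remains of $M^+$ is simply connected with compact boundary, so it is a compact disk. Thus $M$ is a properly immersed sphere with $k$ punctures.

Finally, $\nu\ge HT>0$ in the interior of~$M^+$, so the nearest-point projection from $M^+$ to $P$ is a local diffeomorphism there. Along $\partial M^+$ the projection of $M$ has a fold, since $\nu$ vanishes to exactly first order. Join each point of $M^+$ to its mirror image by a geodesic segment. These segments fill out a properly immersed three-manifold with boundary~$M$, and $N$ points out of it.
\end{proof}

\section{Proofs of the main theorems}

\begin{classthm}
For every $H>1$ and $k\ge3$, the map $\Phi\colon\M_k(H)\to\D_k$ is a bijection, and the neck radii of $M$ satisfy $d(R_i)=d_i$.
\end{classthm}

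\begin{proof}
The map is defined by Lemma~\ref{lem:alex} and Proposition~\ref{prop:Phi}. Suppose two surfaces have the same image~$D$. Their height functions are admissible solutions on~$D$, so they agree by Theorem~\ref{thm:unique}. By Proposition~\ref{prop:dual}(b), the upper halves are congruent by an isometry that preserves $P$ and the labels. So $\Phi$ is injective.

Given $D\in\D_k$, Theorem~\ref{thm:exist} and Proposition~\ref{prop:dual}(b) provide a CMC disk that induces the metric~$D$. By Propositions \ref{prop:boundary} and~\ref{prop:ends}, it is the upper half of a coplanar $k$-unduloid with the stated neck radii. So $\Phi$ is surjective. By injectivity, every coplanar $k$-unduloid is one of these.
\end{proof}

\begin{proof}[Proof of the Triunduloid Theorem]
Any three ideal points lie on a circle, so every $3$-unduloid is coplanar. Given a labeling of its ends, exactly one side of the mirror plane makes that labeling positively cyclic. Since the surface has a mirror symmetry, any congruence can be taken to preserve orientation. Thus the labeled $3$-unduloids, up to congruence, form the set $\M_3(H)$. The Classification Theorem and Proposition~\ref{prop:kpoint}(c) identify this set with the triples of distinct points modulo rotation.

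Three numbers in $(0,\pi]$ are the mutual distances of such a triple exactly when they satisfy the four stated inequalities. The distances determine the triple up to $\mathsf O(3)$. A triple is a rotation of its mirror image exactly when it lies on a great circle, and this happens exactly when one of the inequalities is an equality.
\end{proof}

\end{document}
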